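# Sample canonical correlations under random permutation: a distribution-free Tracy–Widom limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ and $Y$ be deterministic $p\times n$ and $q\times n$ data matrices, with $p$, $q$ and $n-p-q$ comparable to $n$, and pair their columns by a uniformly random permutation. We prove that the largest sample canonical correlations have the same Tracy–Widom limit as for Gaussian data. The hypothesis can be read off the data: each hat matrix should have polynomially small off-diagonal entries, and its diagonal should satisfy a Lyapunov-type condition. It follows that the Tracy–Widom law holds for pairs of independent vectors with dependent coordinates, including all log-concave vectors, and that it gives the critical values of the permutation test. The proof rests on a Lindeberg principle comparing a random permutation with a Haar orthogonal matrix, applied to a linearization whose resolvent has only small entries at the spectral edge.

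## 1 Introduction

Canonical correlation analysis (CCA), introduced by Hotelling [14], measures the linear dependence between two random vectors $\mathbf x\in\mathbb R^p$ and $\mathbf y\in\mathbb R^q$. Store $n$ paired observations as the columns of matrices $X$ and $Y$. The squared sample canonical correlations $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues of $S_{xx}^{-1}S_{xy}S_{yy}^{-1}S_{yx}$, formed from the sample covariance matrices. Up to zeros, they are also the eigenvalues of $PQP$, where the *hat matrices* $P$ and $Q$ project onto the spans of the centered rows of $X$ and $Y$. Roy's test rejects independence when $\lambda_1$ is large, so one needs the null distribution of $\lambda_1$ when $p$ and $q$ are comparable to $n$.

For Gaussian data, Wachter [23] found the limiting eigenvalue density and Johnstone [16] proved the Tracy–Widom limit. Han, Pan and Yang [12] extended it to independent entries with all moments finite. F. Yang [25] proved an optimal local law and reduced the assumption to $t^4\mathbb P(|x_i|>t)\to0$, and likewise for $\mathbf y$. See [4, 19] for finite rank alternatives and [7] for a survey.

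All these Tracy–Widom results require at least one of the vectors to be a linear image of a vector with independent coordinates. This is a strong structural assumption, and it is hard to check. For a single sample covariance matrix, Chen and Lyu [8] have recently replaced it by concentration of quadratic forms. In applications of CCA one often avoids it by permuting the observations [24]. To our knowledge, the limit of this permutation distribution was not known in the proportional regime.

In this paper we prove the Tracy–Widom law with *the permutation as the only source of randomness* (Theorem 2.2). We assume that, for some $\tau>0$,
$$\max_{i\ne j}|P_{ij}|\le n^{-\tau},\qquad \sum_i\Big|P_{ii}-\frac pn\Big|^3\le n^{-\tau},$$
and likewise for $Q$. For $p=q=1$, the permutation distribution of the sample correlation is governed by Hoeffding's combinatorial central limit theorem [13]. Our result is a counterpart of that theorem at the spectral edge. Since independent samples are exchangeable, it implies the unconditional Tracy–Widom law for a large class of vectors (Theorem 2.4). The class contains all log-concave vectors, and all vectors with independent coordinates and bounded $(4+\tau)$-th moments.

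At the level of limiting densities, the relation between random permutations and Haar matrices was studied in [1, 20]. At the edge, the closest result we know is the universality theorem of Huang, McKenzie and Yau [15] for random regular graphs. It uses the locally tree-like structure of the graph, which general hat matrices do not have.

Our proof has three ingredients.

1. We use a linearization, analogous to the Ihara–Bass formula [5], whose resolvent has only small entries near the edge, even on the diagonal. Changing a few entries of the permutation matrix is then a small perturbation.
2. A three-cycle is a plane rotation by $2\pi/3$. The squares of the corresponding infinitesimal rotations average to a multiple of the Laplacian of $\mathrm{SO}(n-1)$. Averaging over the powers of a three-cycle removes all terms of order one and two. This gives a Lindeberg principle along Brownian motion on the group.
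3. We carry a local law backwards along this flow, starting from the Haar case. The third order term is of critical size on the Tracy–Widom scale, and we show that it cancels by applying one random transposition.

Conjugating a projection by Brownian motion is Voiculescu's liberation process; see [10]. Switchings were compared with a diffusion in [6]. The Green function comparison is in the spirit of [11], and the use of a cutoff and of self-consistent comparison is in the spirit of [22, 18].

Section 2 states the results and Section 3 collects tools. Section 4 derives Theorem 2.2 from the local law, Section 5 treats random samples, and Section 6 proves the local law.

**Conventions.** Constants $C,c>0$ do not depend on $n$. An event has *high probability* if its probability is at least $1-n^{-K}$ for every fixed $K$ and all large $n$. We write $\xi\prec\xi'$ or $\xi=O_\prec(\xi')$ if, for every $\varepsilon>0$, $|\xi|\le n^\varepsilon\xi'$ with high probability. Estimates are uniform in all indices and in the projections that satisfy the stated assumptions.

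## 2 Definitions and main results

### 2.1 The model

Let $\mathcal H=\{\mathbf v\in\mathbb R^n:\sum_iv_i=0\}$ and $N=n-1$. Let $P$ and $Q$ be orthogonal projections onto subspaces of $\mathcal H$ of dimensions $p\ge q$, and put $c_1=p/N$, $c_2=q/N$.

For an orthogonal operator $O$ on $\mathcal H$, set $Q_O=OQO^T$. Let $\lambda_1(O)\ge\dots\ge\lambda_q(O)$ be the eigenvalues of the compression of $P$ to the range of $Q_O$. Throughout, $\Pi$ is a uniformly random permutation matrix, restricted to $\mathcal H$. If $P,Q$ are the hat matrices of $X,Y$, then the $\lambda_j(\Pi)$ are the squared sample canonical correlations after the columns of $Y$ have been permuted.

**Assumption 2.1.** There is a constant $\tau>0$ such that
$$\tau\le c_2\le c_1,\qquad c_1+c_2\le1-\tau, \tag{2.1}$$
and each of the four quantities
$$\max_{i\ne j}|P_{ij}|,\qquad \max_{i\ne j}|Q_{ij}|,\qquad \sum_i\Big|P_{ii}-\frac pn\Big|^3,\qquad \sum_i\Big|Q_{ii}-\frac qn\Big|^3 \tag{2.2}$$
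is at most $n^{-\tau}$.

### 2.2 The Tracy–Widom limit

Define
$$\sigma=\sqrt{c_1c_2(1-c_1)(1-c_2)},\qquad \lambda_+=c_1+c_2-2c_1c_2+2\sigma,\qquad c_{TW}=\Big[\frac{\lambda_+^2(1-\lambda_+)^2}{\sigma}\Big]^{1/3}.$$
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, the edge limit of the GOE. Its top point has the type-1 Tracy–Widom law.

**Theorem 2.2.** *Let $P,Q$ be deterministic and satisfy Assumption 2.1. For every fixed $k$,*
$$\Big(n^{2/3}\,\frac{\lambda_j(\Pi)-\lambda_+}{c_{TW}}\Big)_{1\le j\le k}\ \Longrightarrow\ (\mathfrak a_j)_{1\le j\le k}. \tag{2.3}$$

We now turn to random samples.

**Definition 2.3.** A sequence of random vectors in $\mathbb R^p$, $p\to\infty$, is *regular* if each is an invertible affine image of a vector $\mathbf x$ with mean zero and identity covariance, such that for some constants $\tau,C_0>0$,
$$\sup_{\|\mathbf v\|=1}\mathbb E|\mathbf v^T\mathbf x|^{4+\tau}\le C_0,\qquad \sup_{\|M\|\le1}\mathbb E\min\Big\{1,\frac{|\mathbf x^TM\mathbf x-\operatorname{Tr}M|}{p}\Big\}^3\le C_0p^{-1-\tau}. \tag{2.4}$$

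The second condition lets quadratic forms fluctuate on a scale almost as large as $p^{2/3}$. The scale for independent coordinates is $p^{1/2}$.

**Theorem 2.4.** *Suppose (2.1) holds, and take $n$ independent copies of a pair $(\mathbf x,\mathbf y)$ whose two marginals are regular.*

1. *Conditionally on the data, (2.3) holds in probability, whatever the dependence between $\mathbf x$ and $\mathbf y$.*
2. *If $\mathbf x$ and $\mathbf y$ are independent, the squared sample canonical correlations themselves satisfy (2.3).*
3. *All nondegenerate log-concave vectors are regular. So are vectors with independent standardized coordinates whose $(4+\tau)$-th moments are uniformly bounded.*

**Remark 2.5.** If $c_1-c_2\ge\tau$, we may replace $P$ by $I_{\mathcal H}-P$. This gives the Tracy–Widom law for the smallest canonical correlations as well.

**Remark 2.6.** Some condition on the diagonals is necessary. Let $P$ and $Q$ project onto the vectors of $\mathcal H$ supported on $p+1$ and $q+1$ given coordinates. Their off-diagonal entries are $O(1/n)$. After permutation the two supports share at least two points with probability $1-o(1)$, and then $\lambda_1=1$.

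We do not claim that Assumption 2.1 is optimal. In particular, for independent coordinates Theorem 2.4 needs $4+\tau$ moments, slightly more than the tail condition of [25].

### 2.3 The linearization and local law

From now on all operators act on $\mathcal H$ or $\mathcal H\oplus\mathcal H$. Let $\mathbf e_i$ be the projection onto $\mathcal H$ of the $i$-th standard basis vector. Then
$$\sum_i\mathbf e_i=0,\qquad \sum_i\mathbf e_i\mathbf e_i^T=I,\qquad \|\mathbf e_i\|^2=N/n. \tag{2.5}$$
We write $Z_{ij}=\mathbf e_i^TZ\mathbf e_j$. The operators
$$A=\frac{P-c_1}{\sqrt{c_1(1-c_1)}},\qquad B=\frac{Q-c_2}{\sqrt{c_2(1-c_2)}}$$
are traceless and bounded, with bounded inverses.

For $z\notin\mathbb R$, let $u=u(z)$ be the solution of $z=\lambda_++\sigma(1-u)^2/u$ with $|u|<1$. We only use $z=\lambda_++o(1)$, where $|u-1|\le C|z-\lambda_+|^{1/2}$. Define the complex symmetric operators
$$H(z,O)=\begin{pmatrix}A^{-1}&-O\\-O^T&(uB)^{-1}\end{pmatrix},\qquad G(z,O)=H(z,O)^{-1}. \tag{2.6}$$

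For real vectors $x,y\in\mathcal H\oplus\mathcal H$, put $G_{xy}=x^TGy$. Let $\mathcal I_1,\mathcal I_2$ be two copies of $\{1,\dots,n\}$. We identify $i\in\mathcal I_1$ with $(\mathbf e_i,0)$ and $a\in\mathcal I_2$ with $(0,\mathbf e_a)$, so that $G$ becomes a $2n\times2n$ matrix. For a symmetric matrix $Z$, define
$$\|Z\|_\star^3=\max\Big\{\max_x\sum_y|Z_{xy}|^3,\ \sum_x|Z_{xx}|^3\Big\}.$$
Since $\sum_jA_{ij}^2\le\|A\|^2$, Assumption 2.1 implies $\|A\|_\star+\|B\|_\star\le Cn^{-\tau/3}$.

By (2.1), $\tau\le1/3$. We fix
$$\delta=\tau/100,\qquad \theta=n^{-\delta/8},\qquad \eta_0=n^{-2/3+\delta},\qquad z_0=\lambda_++\mathrm i\eta_0.$$

**Theorem 2.7 (Local law).** *Suppose (2.1) holds and $\|A\|_\star+\|B\|_\star\le n^{-\tau/4}$. Then*
$$\|G(z_0,\Pi)\|_\star\prec\theta.$$

## 3 Basic notations and tools

Put
$$\alpha=\frac{1-2c_1}{\sqrt{c_1(1-c_1)}},\qquad \beta=\frac{1-2c_2}{\sqrt{c_2(1-c_2)}}.$$
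Then $A^{-1}=A-\alpha$ and $B^{-1}=B-\beta$, and (2.1) gives $\alpha+\beta\ge c$. Set $B_O=OBO^T$ and
$$R=\sigma\big[z-(P+Q_O-I)^2\big]^{-1},\qquad \begin{pmatrix}\mathcal G_{11}&\mathcal G_{12}\\ \mathcal G_{21}&\mathcal G_{22}\end{pmatrix}=\begin{pmatrix}I&0\\0&O\end{pmatrix}G\begin{pmatrix}I&0\\0&O^T\end{pmatrix}.$$
The operator $R$ commutes with $A$ and $B_O$.

**Lemma 3.1.** *For orthogonal $O$,*
$$\mathcal G_{11}=R(u^{-1}A-B_O+\beta),\qquad \mathcal G_{22}=R(B_O-uA+u\alpha),\qquad \mathcal G_{12}=\mathcal G_{21}^T=R(AB_O-u). \tag{3.1}$$
*In particular $\|G\|\le C/|\operatorname{Im}z|$. Moreover, $\det H(z,O)$ equals $\prod_j(z-\lambda_j(O))$ times a nonzero factor independent of $O$.*

*Proof.* Let $W=AB_O$. Multiplying out gives
$$\sigma(W+W^{-1})=(P+Q_O-I)^2-\lambda_++2\sigma.$$
Hence $R^{-1}=u+u^{-1}-W-W^{-1}$ and $(I-uW)^{-1}=R(u^{-1}-W^{-1})$. Block inversion gives
$$\mathcal G_{11}=(I-uW)^{-1}A,\qquad \mathcal G_{12}=(I-uW)^{-1}uW,\qquad \mathcal G_{22}=uB_O(I-uW)^{-1}, \tag{3.2}$$
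and (3.1) follows.

By the CS decomposition, $\mathcal H$ is the orthogonal sum of $q$ invariant planes on which $P$ and $Q_O$ have rank one, a space of dimension $p-q$ on which $(P,Q_O)=(1,0)$, and a space of dimension $N-p-q$ on which both vanish. On the $j$-th plane, $\det W=1$ and $(P+Q_O-I)^2=\lambda_j$. So $\det(I-uW)=u(z-\lambda_j)/\sigma$ there, which proves the last claim. ∎

Next we perturb $O$. Let $\mathcal J$ be a set of at most twelve real vectors, each lying in one of the two summands of $\mathcal H\oplus\mathcal H$. Put
$$\gamma=\max_{x,y\in\mathcal J}|G_{xy}|,\qquad \gamma_x=\max_{y\in\mathcal J}|G_{xy}|.$$
A *local perturbation* of $O$ is $O+\sum v_{xy}\,xy^T$. Here $x\in\mathcal J$ lies in the first summand, $y\in\mathcal J$ lies in the second, and the real coefficients $v_{xy}$ are bounded by a constant. We write $\mathrm D^r$ for a derivative of order $r$ in these coefficients.

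**Lemma 3.2.** *If $\gamma=o(1)$ at $O$, then $H$ is invertible at every local perturbation. There, for fixed $r\ge1$ and any vectors $x,y$,*
$$|\mathrm D^rG_{xy}|\le C\gamma_x\gamma_y\gamma^{r-1},\qquad |\mathrm D^r\log\det H|\le C\gamma^r. \tag{3.3}$$
*The entry $G_{xy}$ changes by $O(\gamma_x\gamma_y)$, and $\gamma,\gamma_x$ change by at most a factor $2$.*

*Proof.* Let $J$ have the vectors of $\mathcal J$ as columns. The perturbed operator is $H-JVJ^T$, where $V$ is bounded and linear in the coefficients. With $\Gamma=J^TGJ$, its inverse is $G+GJV(I-\Gamma V)^{-1}J^TG$ and its determinant is $\det H\det(I-\Gamma V)$. Expand in powers of $\Gamma V$. ∎

We call $i\in\mathcal I_1$ and $a\in\mathcal I_2$ *partners* under $\Pi$ if $\Pi\mathbf e_a=\mathbf e_i$, and write $a=\bar i$, $i=\bar a$. When $\mathcal J$ consists of indices, $\gamma^\circ$ denotes the maximum defining $\gamma$ with the pairs of partners left out.

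If $O$ is Haar distributed, the $\lambda_j(O)$ have the law of the squared canonical correlations of independent standard Gaussian $p\times N$ and $q\times N$ matrices. Let $m(z)=q^{-1}\sum_j(\lambda_j-z)^{-1}$. Let $m_c$ be the Stieltjes transform of the Wachter law with parameters $c_1,c_2$, and let $\lambda_j^c$ be its quantiles. These satisfy $\operatorname{Im}m_c(z_0)\le C\eta_0^{1/2}$ and $\lambda_+-\lambda_j^c\asymp((j-1)/n)^{2/3}$. We quote the Gaussian case of [25, Theorems 2.5 and 2.14].

**Lemma 3.3.** *Suppose (2.1) holds and $O$ is Haar distributed. Then the $\lambda_j(O)$ satisfy (2.3), and*
$$|\lambda_j-\lambda_j^c|\prec j^{-1/3}n^{-2/3}\quad(j\le q/2),\qquad |m(z_0)-m_c(z_0)|\prec(n\eta_0)^{-1}.$$

We now construct the flow. Let $\zeta=e^{2\pi\mathrm i/3}$. For a triple $\mathbf i=(i_0,i_1,i_2)$ of distinct indices and a complex number $|w|\le1$, put
$$\omega=\frac1{\sqrt3}\sum_{l=0}^2\zeta^{-l}\mathbf e_{i_l},\qquad T_{\mathbf i}(w)=I+2\operatorname{Re}\big[(w-1)\omega\omega^*\big].$$
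Then $T_{\mathbf i}(e^{\mathrm i\psi})$ is a plane rotation through the angle $\psi$, and $T_{\mathbf i}(\zeta)$ is the three-cycle $(i_0\,i_1\,i_2)$. Below, $\mathbf i$ is uniformly random and independent of everything else.

Let $U_t$ be the diffusion on $\mathrm{SO}(\mathcal H)$, independent of $\Pi$, with $U_0=I$ and generator
$$\mathscr Lf(U)=n\,\mathbb E_{\mathbf i}\frac{\mathrm d^2}{\mathrm d\psi^2}f\big(UT_{\mathbf i}(e^{\mathrm i\psi})\big)\Big|_{\psi=0}.$$
We run it until time $t_*=(\log n)^2$.

**Lemma 3.4.** *The increments $U_s^TU_t$ are stationary and independent over disjoint intervals. Moreover:*

1. *For $t\ge1$, the law of $U_t$ is within $Cne^{-t/2}$ of Haar measure on $\mathrm{SO}(\mathcal H)$ in total variation.*
2. *For $s\le t$, $(U_s^TAU_t)_{ij}=\kappa_{s,t}A_{ij}+O_\prec(n^{-1/2})$, with $\kappa_{s,t}\in[0,1]$ deterministic.*
3. *If $|t-s|\le n^{-20}$, then $\|U_t-U_s\|\le n^{-8}$ with high probability.*

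*Proof.* Give $\mathfrak{so}(\mathcal H)$ the inner product $\frac12\operatorname{Tr}Z^TZ'$. The generators $K_{\mathbf i}$ of our rotations are unit vectors, and $\mathbb E\,K_{\mathbf i}\otimes K_{\mathbf i}$ is invariant under permutations. The symmetric group acts irreducibly on $\mathfrak{so}(\mathcal H)\cong\bigwedge^2\mathcal H$, so this symmetric operator is scalar. Thus $\mathscr L$ is $2n/(N(N-1))$ times the Laplacian.

The Ricci curvature is $(N-2)/2$, so $\mathscr L$ satisfies the Bakry–Émery condition $CD(1/2,\infty)$. The reverse local Poincaré inequality [3, Theorem 4.7.2] gives $\|\nabla e^{t\mathscr L}f\|_\infty\le C\sqrt n\,e^{-t/2}\|f\|_\infty$ for $t\ge1$. The diameter of the group is $O(\sqrt n)$, which proves (1).

By the local log-Sobolev inequality [3, Theorem 5.5.2], a $1$-Lipschitz function of $U_t$ is sub-Gaussian about its mean, with variance proxy $C\min(t,1)/n$. The Laplacian acts as a nonpositive scalar in the defining representation and on traceless symmetric operators. Hence $\mathbb EU_t=e^{-2nt/N}I$, and $\mathbb EU_t^TAU_t$ is $A$ times a number in $[0,1]$. This proves (3). For (2), apply concentration first to the increment $U_s^TU_t$ and then to $U_s$. ∎

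For a function $\varphi$ on the unit circle, define
$$\mathscr A\varphi=\frac13\sum_{l=0}^2\frac{\mathrm d^2}{\mathrm d\psi^2}\varphi(\zeta^le^{\mathrm i\psi})\Big|_{\psi=0}.$$

**Lemma 3.5 (Lindeberg principle).** *Let $f$ be a smooth function on the orthogonal group of $\mathcal H$, and let $\varphi(w)=f(U_tT_{\mathbf i}(w)\Pi)$. Then*
$$\frac{\mathrm d}{\mathrm dt}\mathbb Ef(U_t\Pi)=n\,\mathbb E\,\mathscr A\varphi. \tag{3.4}$$
*We have $\mathscr Aw^3=\mathscr A\bar w^3=-9$, and $\mathscr A$ annihilates every other monomial in $w,\bar w$ of degree at most three. In particular, if $\varphi$ extends smoothly to the unit disc, then $|\mathscr A\varphi|\le C\sup_{|w|\le1}|\nabla^3\varphi|$.*

*Proof.* Given $\mathbf i$, the matrices $T_{\mathbf i}(\zeta^l)\Pi$ all have the same law. Averaging the generator over them gives (3.4). On the circle, $\mathscr Aw^r$ equals $-r^2$ if $3\mid r$ and is zero otherwise. For the last claim, subtract the quadratic Taylor polynomial. ∎

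Conditioning shows that (3.4) also holds when $f$ depends on the path of $U$ up to an earlier time.

## 4 Proof of Theorem 2.2

In this section we assume Theorem 2.7. Let $\eta=n^{-2/3-\delta}$. Let $\mathcal Z$ be a set of boundedly many points, closed under conjugation, with
$$|z-\lambda_+|\le Cn^{-2/3},\qquad |\operatorname{Im}z|\ge\eta.$$
Put $L(z,O)=\sum_j\log(z-\lambda_j(O))$, with the principal branch. Let
$$f(O)=F\big((L(z,O))_{z\in\mathcal Z}\big),$$
where $F$ is a fixed smooth real function of the real and imaginary parts, bounded together with all its derivatives.

**Proposition 4.1.** *Under Assumption 2.1, for Haar distributed $O$,*
$$|\mathbb Ef(\Pi)-\mathbb Ef(O)|\le C\theta^3(\log n)^2.$$

By Lemma 3.4(1), $U_{t_*}\Pi$ is Haar up to a negligible error. So it is enough to bound (3.4) by $C\theta^3$.

Condition on $U_t$ and replace $P$ by $U_t^TPU_t$. By Lemma 3.4(2), the hypothesis of Theorem 2.7 then holds with high probability. It therefore suffices to prove, under that hypothesis,
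$$n\,|\mathbb E\,\mathscr A\varphi|\le C\theta^3,\qquad \varphi(w)=f(T_{\mathbf i}(w)\Pi). \tag{4.1}$$
At orthogonal matrices all quantities below are polynomially bounded, by Lemma 3.1. We may thus ignore the complements of high probability events.

### 4.1 Resolvent bounds below the eigenvalue spacing

**Lemma 4.2.** *With high probability, for all $z\in\mathcal Z$ and all indices $x,y$,*
$$|G_{xy}(z,\Pi)-G_{xy}(z_0,\Pi)|\le Cn^{-1/3+3\delta}.$$

*Proof.* For $O=\Pi$, the entries of the $\mathcal G_{kl}$ are those of $G$, relabelled. From (3.1) and the formula for $R^{-1}$,
$$I+\mathcal G_{12}+\mathcal G_{21}=R(\beta A+\alpha B_\Pi-\alpha\beta+u^{-1}-u).$$
Together with the first two identities of (3.1), this is a linear system for $R,RA,RB_\Pi$ with scalar coefficients. At $u=1$ its determinant is $\pm(\alpha+\beta)^2$. So these three operators are linear combinations of $I$ and the $\mathcal G_{kl}$ with bounded coefficients.

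Write $R_0=R(z_0)$. By Theorem 2.7, with high probability $R_0$ and $R_0A$ have bounded entries, and the rows of $R_0$ have bounded $\ell^3$ norm. Hölder's inequality and (2.5) then give $\|R_0\mathbf e_i\|\le Cn^{1/6}$. By the spectral theorem, $\|R(z)\mathbf e_i\|\le Cn^{2\delta}\|R_0\mathbf e_i\|$.

Let $Z$ be any of the polynomials in $A,B_\Pi$ that occur in (3.1). Since $Z$ commutes with $R_0$, the resolvent identity gives
$$\big|[(R(z)-R_0)Z]_{ij}\big|\le C\eta_0\|R(z)\mathbf e_i\|\,\|R_0\mathbf e_j\|\le Cn^{-1/3+3\delta}.$$
It remains to replace $u(z)$ by $u(z_0)$ in $Z$. This produces entries of $R_0$ and $R_0A$ multiplied by $O(\eta_0^{1/2})$. ∎

Set $\Theta=n^{4\delta}$. By Theorem 2.7 and Lemma 4.2, with high probability and for all $z\in\mathcal Z$,
$$\|G\|_\star\le\Theta,\qquad \max_x\sum_y|G_{xy}|^4+\sum_x|G_{xx}|^4\le\theta^3. \tag{4.2}$$
In particular, Lemma 3.2 applies to any set of at most twelve indices. For the rest of this section, $|G_{xy}|$, $\gamma$ and $\gamma_x$ denote maxima over $z\in\mathcal Z$.

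Let $\mathcal J$ consist of at most six uniformly chosen indices, with any prescribed pattern of coincidences, together with their partners. Then
$$\mathbb E\gamma^3\le C\Theta^3/n,\qquad \mathbb E\gamma^4\le C\theta^3/n. \tag{4.3}$$
For entries that do not join partners, this follows directly from (4.2). For the others, take $\mathcal J=\{j,k,\bar j,\bar k\}$ with $j\ne k$, and consider
$$\Pi^{jk}=(j\,k)\Pi=\Pi-(\mathbf e_j-\mathbf e_k)(\mathbf e_{\bar j}-\mathbf e_{\bar k})^T. \tag{4.4}$$
No two indices of $\mathcal J$ are partners under both $\Pi$ and $\Pi^{jk}$. Hence Lemma 3.2 gives
$$\gamma\le\gamma^\circ(\Pi)+\gamma^\circ(\Pi^{jk})+C\gamma^2.$$
The last term can be absorbed, and $\Pi^{jk}$ is uniform. This proves (4.3).

We extend $L$, and hence $f$, to local perturbations of $\Pi$ by continuing $\log\det H$. Then $|\mathrm D^rf|\le C\gamma^r$. By Lemma 3.1, the extension agrees with $L$ modulo $2\pi\mathrm i$ at orthogonal matrices. On the circle $T_{\mathbf i}(e^{\mathrm i\psi})\Pi$ it agrees exactly, by continuity.

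It also agrees exactly after a transposition. Indeed, the old and new ranges of $Q_\Pi$ share a subspace of dimension $q-1$. By interlacing, the two counting functions differ by at most one, so $\operatorname{Im}L$ changes by at most $\pi$. The extension changes by $o(1)$.

### 4.2 Reduction to a third derivative

Let $\partial_{ia}$ be the derivative at $\Pi$ in the direction $\mathbf e_i\mathbf e_a^T$.

**Lemma 4.3.** *We have*
$$n\,\mathbb E\,\mathscr A\varphi=-\frac1n\sum_{i,a}\mathbb E\,\partial_{ia}^3f+O(\theta^3).$$

*Proof.* Put $\Omega=\omega(\Pi^T\bar\omega)^T$. Then
$$T_{\mathbf i}(w)\Pi=\Pi+(w-1)\Omega+(\bar w-1)\bar\Omega.$$
Expanding to third order at $w=1$ and using Lemma 3.5, we get
$$\mathscr A\varphi=-3\operatorname{Re}\mathrm D^3f(\Pi)[\Omega,\Omega,\Omega]+O(\gamma^4).$$

We now decouple the two factors of $\Omega$. Choose $k_0,k_1,k_2$ uniformly so that all six indices are distinct. Replace $\Pi$ by $\Pi'=(i_0\,k_0)(i_1\,k_1)(i_2\,k_2)\Pi$, which leaves the expectation unchanged. This turns $\Omega$ into $\omega\widetilde\omega^T$, where
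$$\widetilde\omega=\frac1{\sqrt3}\sum_l\zeta^l\mathbf e_{\bar k_l}$$
and partners are taken under $\Pi$.

Moving the point of evaluation from $\Pi'$ back to $\Pi$ costs $O(\gamma^4)$. Making the six indices independent costs $O(\Theta^3/n^2)$ in expectation, by (4.3). For independent indices, (2.5) gives
$$\mathbb E\,\omega^{\otimes3}=\mathbb E\big[\widetilde\omega^{\otimes3}\mid\Pi\big]=\frac1{\sqrt3\,n}\sum_i\mathbf e_i^{\otimes3}.$$
The lemma now follows from (4.3). ∎

### 4.3 Cancellation of the third derivative

Taking absolute values in Lemma 4.3 gives only $O(\Theta^3)$. The next lemma completes the proof of (4.1), and hence of Proposition 4.1.

**Lemma 4.4.** *We have $n^{-1}\sum_{i,a}\mathbb E\,\partial_{ia}^3f=O(\theta^3)$.*

*Proof.* We have $\partial_{ia}L=-2G_{ia}$ and $\partial_{ia}G_{xy}=G_{xi}G_{ay}+G_{xa}G_{iy}$. So $\partial_{ia}^3f$ is a fixed linear combination of terms
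$$h\,G_{ia}Z,\qquad Z=G_{ia}G_{ia}\quad\text{or}\quad Z=G_{ii}G_{aa}.$$
Here $h$ is a derivative of $F$ and does not depend on $i,a$. Each factor $G$ has its own spectral parameter in $\mathcal Z$.

By (3.2), $G_{ia}=u\sum_jG_{ij}B_{\bar ja}$. Put $\Phi_j=hG_{ij}Z$. Since $\Pi^{jk}$ is uniform,
$$\frac1n\sum_{i,a}\mathbb E\,hG_{ia}Z=\frac u{n^2}\sum_{i,a,j,k}\mathbb E\,B_{\bar ka}\Phi_j(\Pi^{jk}), \tag{4.5}$$
where partners are taken under $\Pi$. We expand $\Phi_j(\Pi^{jk})$ around $\Pi$, using (4.4).

*Order zero.* This term vanishes because $\sum_kB_{\bar ka}=0$.

*Order one.* The direction $\mathbf e_j\mathbf e_{\bar j}^T$ contributes zero for the same reason. The direction $\mathbf e_k\mathbf e_{\bar k}^T$ contributes zero because $\sum_j\Phi_j$ vanishes identically. Summing the other two directions over $k$ gives
$$\frac u{n^2}\sum_{i,a,j}\mathbb E\,\mathrm D\Phi_j\big[\mathbf e_j(B\mathbf e_a)^T+(\Pi B\mathbf e_a)\mathbf e_{\bar j}^T\big]. \tag{4.6}$$
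From $GH=I$ and $B^{-1}=B-\beta$ we obtain
$$G\binom0{B\mathbf e_a}=u\binom0{\mathbf e_a}+uG\binom{\mathbf e_{\bar a}}0+\beta G\binom0{\mathbf e_a},\qquad G\binom{\Pi B\mathbf e_a}0=\frac1uG\binom0{\mathbf e_a}-\binom0{B\mathbf e_a}. \tag{4.7}$$

Insert these identities into (4.6). The term $u\binom0{\mathbf e_a}$ contributes only when it is paired with the index $a$ of a factor of $Z$, because the other available indices $i,j$ lie in $\mathcal I_1$. It produces constant multiples of
$$hG_{ij}G_{ij}G_{ia}\qquad\text{or}\qquad hG_{ij}G_{ii}G_{ja}.$$
Both sum to zero over $a$, by (2.5).

Every other term is a bounded factor times four entries with indices among $i,a,j$ and their partners. These are entries of $G$, except that one may be $B_{aa}$ or $B_{\bar ja}$. The fourth powers of the latter have average at most $\|B\|_\star^4/n\le\theta^3/n$. By (4.3), the expression (4.6) is $O(\theta^3)$.

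*The remainder.* Fix $j,k$ and take $\mathcal J=\{j,k,\bar j,\bar k\}$. On the segment from $\Pi$ to $\Pi^{jk}$, Lemma 3.2 gives $|\mathrm D^rh|\le C\gamma^r$ and $|\mathrm D^rG_{ij}|\le C\gamma_i\gamma^r$. For the two choices of $Z$, the product rule bounds $|\mathrm D^2\Phi_j|$ by a constant times, respectively,
$$\gamma_i\big(\gamma|G_{ia}|+\gamma_i\gamma_a\big)^2\qquad\text{or}\qquad\gamma_i\big(\gamma|G_{ii}|+\gamma_i^2\big)\big(\gamma|G_{aa}|+\gamma_a^2\big).$$
By (4.2), $\sum_x\gamma_x^3+\sum_x|G_{xx}|^3\le C\Theta^3$ and $\sum_{i,a}|G_{ia}|^3\le n\Theta^3$. In both cases Hölder's inequality yields
$$\sum_{i,a}|B_{\bar ka}|\sup|\mathrm D^2\Phi_j|\le C\|B\|_\star\,\Theta^3\big(\Theta^2+n^{2/3}\gamma^2\big).$$
Average over $j,k$ and use (4.3). The remainder in (4.5) is at most $Cn^{-\tau/4}\Theta^5=Cn^{-5\delta}\le C\theta^3$. ∎

### 4.4 Counting eigenvalues

*Proof of Theorem 2.2.* Fix $s\in\mathbb R$. Let $E=\lambda_++sc_{TW}n^{-2/3}$ and $\xi_j=(\lambda_j-E)/\eta$. Define
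$$\mathcal N_E=\frac1\pi\operatorname{Im}\big[2L(E+\mathrm i\eta)-L(E+2\mathrm i\eta)\big]=\sum_j\Big(\frac12+\frac{2\arctan\xi_j-\arctan(\xi_j/2)}\pi\Big),$$
$$\mathcal M_E=\operatorname{Re}\big[L(E+2\mathrm i\eta)-L(E+\mathrm i\eta)\big]=\frac12\sum_j\log\frac{\xi_j^2+4}{\xi_j^2+1}.$$
The $j$-th summand of $\mathcal N_E$ differs from $\mathbf 1(\xi_j>0)$ by $O((1+|\xi_j|)^{-3})$. Hence
$$\big|\#\{j:\lambda_j>E\}-\mathcal N_E\big|\le C\mathcal M_E. \tag{4.8}$$

Consider first the Haar case. The Airy$_1$ process has no fixed atoms, so $\min_j|\lambda_j-E|\ge n^{-2/3-\delta/4}$ with probability $1-o(1)$. Use this for $j\le n^{\delta/2}$, and the rigidity estimate of Lemma 3.3 for larger $j$. With probability $1-o(1)$ we get
$$\mathcal M_E\le C\eta^2\sum_j(\lambda_j-E)^{-2}\le Cn^{-\delta}.$$

By Proposition 4.1, $\mathcal M_E\to0$ in probability for $\Pi$ as well. Now apply the proposition to smooth functions of $(\mathcal N_{E_1},\dots,\mathcal N_{E_k})$ for $k$ such energies. By (4.8), the probability of
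$$\bigcap_{l\le k}\{\lambda_l\le E_l\}=\bigcap_{l\le k}\big\{\#\{j:\lambda_j>E_l\}<l\big\}$$
differs by $o(1)$ between the two models. Lemma 3.3 finishes the proof. ∎

## 5 Proof of Theorem 2.4

We show that the hat matrix of a regular vector has rank $p$ and satisfies the bounds on (2.2), for some smaller $\tau$, with probability $1-o(1)$. The same then holds for $Q$. Theorem 2.2 holds for every admissible sequence of projections, hence uniformly, so part (1) follows. Part (2) follows because independence gives $(P,Q)\overset d=(P,Q_\Pi)$.

By affine invariance we may assume that $\mathbf x$ satisfies (2.4), with the same $\tau$ as in (2.1). The vector $\mathbf z=(1,\mathbf x)\in\mathbb R^{p+1}$ has $\mathbb E\mathbf z\mathbf z^T=I$ and satisfies the same bounds with another constant. Let $S=n^{-1}\sum_l\mathbf z_l\mathbf z_l^T$, and let $S^{(i)},S^{(ij)}$ be this sum without the indicated terms. If $S$ is invertible, then $P$ has rank $p$ and
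$$P_{ij}+n^{-1}=n^{-1}\mathbf z_i^TS^{-1}\mathbf z_j.$$

**Lemma 5.1.** *With probability $1-o(1)$, $S^{(ij)}\ge cI$ for all $i,j$.*

*Proof.* Split the sample into $\lceil20/\tau\rceil$ nearly equal blocks. It suffices to prove the bound after deleting any two given blocks. From the remaining observations, take disjoint groups of sizes $n_1=\lfloor(1-\tau/2)n\rfloor$ and $n_2=\lfloor\tau n/4\rfloor$.

The Marchenko–Pastur law holds whenever $(\mathbf z^TM\mathbf z-\operatorname{Tr}M)/p\to0$ in probability for all $M$ of bounded norm [26]. So it holds for the first group. For a small constant $c_0$, the eigenvectors of that group's contribution to $S$ with eigenvalue below $c_0$ span a space $\mathcal V$ with $\dim\mathcal V/n\to0$ in probability. Let $\mathcal K$ be the set of unit vectors within distance $\varepsilon$ of $\mathcal V$. On unit vectors outside $\mathcal K$, the quadratic form of the first group is at least $c_0\varepsilon^2$.

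On $\mathcal K$ we use the second group and Mendelson's small ball method [21]. Let $\Psi(\mathbf v)$ be the average of $\min(|\mathbf v^T\mathbf z_l|,1)$ over that group. The Paley–Zygmund inequality gives $\mathbb E\Psi(\mathbf v)\ge c'$. Conditionally on the first group, symmetrization and contraction give
$$\mathbb E\sup_{\mathcal K}|\Psi-\mathbb E\Psi|\le4\sqrt{\dim\mathcal V/n_2}+4\varepsilon\sqrt{(p+1)/n_2}.$$
For small fixed $\varepsilon$, the bounded differences inequality shows that $\inf_{\mathcal K}\Psi\ge c'/2$ with probability $1-o(1)$. The quadratic form of the second group is at least $(n_2/n)\Psi^2$. ∎

*The diagonal.* Put
$$M_i=(S^{(i)})^{-1}\mathbf 1(S^{(i)}\ge cI),\qquad \varepsilon_i=n^{-1}(\mathbf z_i^TM_i\mathbf z_i-\operatorname{Tr}M_i).$$
On the event of Lemma 5.1, $|\operatorname{Tr}M_i-\operatorname{Tr}S^{-1}|\le C$, since the two matrices are bounded and differ by rank one. With $g(t)=t/(1+t)$, the Sherman–Morrison formula gives
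$$P_{ii}+n^{-1}=g(n^{-1}\mathbf z_i^TM_i\mathbf z_i)=g(n^{-1}\operatorname{Tr}S^{-1})+O\big(\min(1,|\varepsilon_i|)+n^{-1}\big).$$
As $M_i$ is independent of $\mathbf z_i$, (2.4) gives $\mathbb E\sum_i\min(1,|\varepsilon_i|)^3\le Cn^{-\tau}$. Subtract the average over $i$, which is $(p+1)/n$ on the left. By Markov's inequality, $\sum_i|P_{ii}-p/n|^3\le n^{-\tau/2}$ with probability $1-o(1)$.

*The off-diagonal entries.* Taking $M=I$ in (2.4) shows that $\max_l\|\mathbf z_l\|^2\le3n$ with probability $1-o(1)$. The Woodbury formula gives
$$|P_{ij}+n^{-1}|\le n^{-1}\big|\mathbf z_i^T(S^{(ij)})^{-1}\mathbf z_j\big|.$$
Condition on all observations except $\mathbf z_i$. If $S^{(ij)}\ge cI$ and $\|\mathbf z_j\|^2\le3n$, then by (2.4) the right side exceeds $n^{-\tau/20}$ with probability at most $Cn^{-2-\tau/4}$. A union bound completes the proof of (1) and (2).

*Part (3).* For independent coordinates, the first bound in (2.4) is Rosenthal's inequality. For the second, take $r=2+\tau/2\le3$. Then [2, Lemma B.26] gives $\mathbb E|\mathbf x^TM\mathbf x-\operatorname{Tr}M|^r\le Cp^{r/2}$, so the expectation in (2.4) is $O(p^{-1-\tau/4})$.

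For an isotropic log-concave vector, the first bound follows from Borell's lemma. Its Poincaré constant is $O(\log p)$ by [17]. The $L^4$ form of the Poincaré inequality gives
$$\|\mathbf x^TM\mathbf x-\operatorname{Tr}M\|_{L^4}\le C\sqrt{\log p}\;\big\|\,\|\mathbf x\|\,\big\|_{L^4}\le C\sqrt{p\log p},$$
which implies the second bound. ∎

## 6 Proof of Theorem 2.7

Throughout this section $z=z_0$.

### 6.1 The Haar case

**Lemma 6.1.** *Let $O$ be Haar distributed, and let $\mathbf v,\mathbf w\in\mathcal H$ be deterministic with norm at most one. Up to errors $O_\prec(n^{-1/3}\theta^2)$,*
$$\mathbf v^T\mathcal G_{11}\mathbf w=\mathbf v^TA\mathbf w,\qquad (O\mathbf v)^T\mathcal G_{22}O\mathbf w=u\,\mathbf v^TB\mathbf w,$$
$$\mathbf v^T\mathcal G_{1l}O\mathbf w=0,\qquad (O\mathbf v)^T\mathcal G_{1l}O\mathbf w=0\qquad(l=1,2).$$

*Proof.* Write $\langle Z\rangle=N^{-1}\operatorname{Tr}Z$. On the $j$-th plane of the CS decomposition, $R$ is the scalar $R_j=\sigma/(z-\lambda_j)$. By (3.1), the traces of $\mathcal G_{11},\mathcal G_{22},\mathcal G_{12}$ on that plane are
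$$R_j(u^{-1}\alpha+\beta),\qquad R_j(\beta+u\alpha),\qquad R_j(u^{-1}-u)-1.$$
So each $\langle\mathcal G_{kl}\rangle$ is an affine function of $m(z)$ with bounded deterministic coefficients.

Replacing $m$ by $m_c$ gives the corresponding trace for two free projections of traces $c_1,c_2$, since their angles follow the Wachter law [9]. In that case $A$ and $B$ are free and centered, so every nonempty alternating word has trace zero. Expanding (3.2) for small $u$ and continuing analytically to $|u|<1$, we see that these traces vanish. Lemma 3.3 therefore gives
$$\langle\mathcal G_{kl}\rangle\prec(n\eta_0)^{-1}\le n^{-1/3}\theta^2.$$
The other traces we need follow from these consequences of (3.2):
$$\mathcal G_{11}A=I+\mathcal G_{12}+\alpha\mathcal G_{11},\qquad \mathcal G_{11}B_O=u^{-1}\mathcal G_{12},$$
$$\mathcal G_{12}B_O=u\mathcal G_{11}+\beta\mathcal G_{12},\qquad B_O\mathcal G_{22}=u(I+\mathcal G_{12})+\beta\mathcal G_{22}.$$
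Moreover, for $Z=\mathcal G_{kl}$, (3.1) and Lemma 3.3 bound the Frobenius norm:
$$\frac{\|Z\|_F}n\le C\Big(\frac1n+\frac{\operatorname{Im}m}{n\eta_0}\Big)^{1/2}\prec n^{-1/2}\eta_0^{-1/4}=n^{-1/3}\theta^2.$$

Now replace $O$ by $V_1OV_2$, where $V_1,V_2$ are independent Haar elements of the orthogonal groups commuting with $P$ and $Q$, respectively. This preserves the law of $O$. It sends $Z$, $O^TZO$ and $ZO$ to $V_1ZV_1^T$, $V_2^TO^TZOV_2$ and $V_1ZOV_2$.

The image of a fixed vector under $V_1^T$ or $V_2$ is a sum of two independent uniform vectors on spheres of dimension comparable to $n$. The Hanson–Wright inequality and polarization therefore give, up to $O_\prec(\|Z\|_F/n)$,
$$\mathbf v^TZ\mathbf w=\mathbf v^T\big(\langle Z\rangle+\langle ZA\rangle A\big)\mathbf w,\qquad \mathbf v^TO^TZO\mathbf w=\mathbf v^T\big(\langle Z\rangle+\langle ZB_O\rangle B\big)\mathbf w,\qquad \mathbf v^TZO\mathbf w=0.$$
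For the nonsymmetric block $\mathcal G_{12}$, polarization treats the symmetric part. For the antisymmetric part, condition on $V_2Q\mathbf v$ and $V_2(I-Q)\mathbf v$. The components of $\mathbf w$ along $Q\mathbf v$ and $(I-Q)\mathbf v$ give a bilinear form in these two independent vectors. The remaining components are mapped to conditionally uniform vectors on spheres. Each contribution is $O_\prec(\|Z\|_F/n)$.

Inserting the traces proves the lemma. ∎

### 6.2 Transport along the flow

At the matrix $U_t\Pi$, the derivatives in Lemma 3.5 involve the entries of $G$ along the moving vectors $U_t\mathbf e_i$. We avoid differentiating these vectors by freezing them on a fine time grid and keeping all their past values.

A *frame* is one of the families
$$\mathsf F_s=\{(U_s\mathbf e_i,0)\}_{i\le n},\qquad \mathsf F'=\{(0,\mathbf e_a)\}_{a\le n}.$$
The frames *available* at time $t$ are $\mathsf F'$ and the $\mathsf F_s$ with $s\in n^{-20}\mathbb Z\cap[0,t]$.

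For $\xi\in\mathbb C$, put $[\xi]=(|\xi|^2+n^{-2})^{1/2}$. The derivatives of $[\xi]^3$ of order $r\le3$ are $O([\xi]^{3-r})$. Let $\mathcal O_t$ be the following collection of functions of $O$, where $\mathsf F$ runs over the available frames and $x$ over all vectors of available frames:
$$\text{rows: }\ o=\theta^{-3}\sum_{y\in\mathsf F}[G_{xy}]^3,\qquad\qquad \text{diagonals: }\ o=\theta^{-3}\sum_{y\in\mathsf F}[G_{yy}]^3.$$
For $t\le t_*$ we have $|\mathcal O_t|\le n^{44}$. Fix an integer $\nu>3$ with $n^{44/\nu}\le\theta^{-1/10}$, and define
$$\Lambda_t(O)=\Big(\sum_{o\in\mathcal O_t}o(O)^\nu\Big)^{1/\nu},\qquad \pi_\ell=\sup_{t\le t_*}\mathbb P\big(\Lambda_t(U_t\Pi)\ge\ell\big).$$
For fixed $O$, $\Lambda_t(O)$ is constant between grid times and can only increase at them.

**Lemma 6.2.** *With high probability, $\Lambda_{t_*}(U_{t_*}\Pi)\le1$.*

*Proof.* An element of $\mathcal O_{t_*}$ involves at most two times $s\le s'$. One of the intervals $[0,s]$, $[s,s']$, $[s',t_*]$ has length at least $t_*/3$. By Lemma 3.4(1), we may replace the increment over that interval by a Haar element of $\mathrm{SO}(\mathcal H)$.

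Condition on $\Pi$ and the other increments. Then $O=U_{t_*}\Pi$ is Haar on one component of the orthogonal group, so Lemma 6.1 applies with its exceptional probabilities at most doubled. Frames before the chosen interval are deterministic. Frames after it consist of vectors $(O\mathbf v,0)$ with $\mathbf v$ deterministic.

By Lemmas 6.1 and 3.4(2), every relevant entry is a bounded multiple of the corresponding entry of $A$ or $B$, or zero, up to $O_\prec(n^{-1/3}\theta^2)$. Since $\|A\|_\star+\|B\|_\star\le\theta^2$, each $o$ is $O_\prec(\theta^3)$. Hence $\Lambda_{t_*}\prec\theta^2$. ∎

Fix an integer $\ell\ge1$. Let $\chi$ be smooth and nondecreasing, equal to $0$ below $\ell+\frac12$ and to $1$ above $\ell+1$. Put $f_t=\chi(\Lambda_t)$. Constants may now depend on $\ell$ and $\nu$.

**Lemma 6.3.** *Between grid times, for every fixed $K$ and all large $n$,*
$$\Big|\frac{\mathrm d}{\mathrm dt}\mathbb Ef_t(U_t\Pi)\Big|\le C\theta^2\pi_\ell+n^{-K}.$$

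*Proof.* We use (3.4). By Lemma 3.4(3), we may assume that $U_t$ is within $n^{-8}$ of its last grid value. The complementary event contributes at most $n^{-K}$, since $\mathscr A\varphi$ is polynomially bounded. As $\|G\|\le n$, bounds for the last available frame then also hold for $\mathsf F_t$.

In this proof, indices in $\mathcal I_1$ denote the vectors of $\mathsf F_t$. Let $\Pi_l=T_{\mathbf i}(\zeta^l)\Pi$, and let $\mathcal J$ consist of $i_0,i_1,i_2$ and their partners. This set is the same for all three $\Pi_l$. The matrices $U_tT_{\mathbf i}(w)\Pi$ with $|w|\le1$ are local perturbations; we call them the *disc*.

*Step 1: stability.* We have $\mathscr A\varphi=0$ unless $\Lambda_t(U_t\Pi_l)\in[\ell+\frac12,\ell+1]$ for some $l$. Assume this. Then, for all available $x$ and $\mathsf F$,
$$\gamma+\gamma_x\le C\theta,\qquad \sum_{y\in\mathsf F}\gamma_y^3\le C\theta^3.$$
By Lemma 3.2, each row and each diagonal changes by $O(\theta^2)$ in $\ell^3$ over the disc. So each $o$ changes by $O(\theta)$, and $\Lambda_t$ changes by $O(\theta^{9/10})$. In particular, $\Lambda_t\in[\ell,\ell+2]$ on the whole disc.

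It also follows that the weights $\mu_o=(o+\theta)^{\nu-3}$ vary by at most a constant factor over the disc. By Hölder's inequality,
$$\sum_o\mu_o\le C|\mathcal O_t|^{3/\nu}\le C\theta^{-3/10}. \tag{6.1}$$

*Step 2: majorants.* For a row with base vector $x$, put $\varrho_o=\gamma^\circ+\gamma_x$. For the diagonal of a frame $\mathsf F$, put
$$\varrho_o=\gamma^\circ+\theta^{-1}\big\|(d_y)_{y\in\mathsf F}\big\|_{\ell^3},\qquad d_y=\max_{k\ne l}|G_{yi_k}G_{y\bar i_l}|+[G_{yy}]\gamma_y.$$
These quantities depend on $\Pi$ and $\mathbf i$. Any two indices of $\mathbf i$ form a uniform pair of distinct indices. Hence, whenever $\Lambda_t(U_t\Pi)\le\ell+2$,
$$\mathbb E_{\mathbf i}(\gamma^\circ)^3+\mathbb E_{\mathbf i}\gamma_x^3\le\frac{C\theta^3}n,\qquad \sum_{y\in\mathsf F}\mathbb E_{\mathbf i}d_y^3\le Cn\Big(\frac{\theta^3}n\Big)^2+C\theta^3\,\frac{\theta^3}n.$$
So for every $o$,
$$\mathbb E_{\mathbf i}\,\varrho_o^3\le C\theta^3/n. \tag{6.2}$$

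*Step 3: derivatives.* Let $\hat\varrho_o=\sum_{l=0}^2\varrho_o(\Pi_l)$. We claim that on the disc
$$|\mathrm D^ro|\le C\hat\varrho_o^{\,r},\qquad r=1,2,3. \tag{6.3}$$
No two indices of $\mathcal J$ are partners under all three $\Pi_l$, and entries within $\mathcal J$ vary by $O(\gamma^2)$. Therefore $\gamma\le C\sum_l\gamma^\circ(\Pi_l)$.

By (3.3), the $r$-th derivative of the row $(G_{xy})_{y\in\mathsf F}$ has $\ell^3$ norm at most $C\theta\gamma_x\gamma^{r-1}$. The chain rule and Hölder's inequality give (6.3) for rows.

For diagonals, set $\Delta_y=\sum_ld_y(\Pi_l)+\gamma\gamma_y$, so that $\|\Delta\|_{\ell^3}\le C\theta\hat\varrho_o$. The first derivative of $G_{yy}$ is a bounded combination of products $G_{yi}G_{ya}$, with $i\in\mathcal J\cap\mathcal I_1$ and $a\in\mathcal J\cap\mathcal I_2$. Up to $O(\gamma\gamma_y^2)$, each product equals its value at a permutation $\Pi_l$ under which $i$ and $a$ are not partners. Thus $|\mathrm DG_{yy}|\le C\Delta_y$, and consequently $[G_{yy}]\gamma_y\le C\Delta_y$, throughout the disc. By (3.3),
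$$[G_{yy}]\,|\mathrm D^rG_{yy}|\le C\big([G_{yy}]\gamma_y\big)(\gamma\gamma_y)\gamma^{r-2}\le C\Delta_y^2\gamma^{r-2},\qquad r=2,3.$$
So the first three derivatives of $[G_{yy}]^3$ are bounded by constants times, respectively,
$$[G_{yy}]^2\Delta_y,\qquad [G_{yy}]\Delta_y^2,\qquad \Delta_y^3+\gamma[G_{yy}]\Delta_y^2.$$
Summing over $y$ with Hölder's inequality proves (6.3).

*Step 4: summation.* By (6.3), $|\mathrm D^r(\Lambda_t^\nu)|\le C\sum_o\mu_o\hat\varrho_o^{\,r}$ for $1\le r\le3$. The function $f_t$ is a fixed smooth function of $\Lambda_t^\nu$. Hence (6.1) and Hölder's inequality give
$$|\mathrm D^3f_t|\le C\theta^{-6/10}\sum_o\mu_o\hat\varrho_o^{\,3}.$$
By Lemma 3.5 and Step 1,
$$|\mathscr A\varphi|\le C\theta^{-6/10}\sum_{l=0}^2\mathbf 1\big(\ell\le\Lambda_t(U_t\Pi_l)\le\ell+2\big)\sum_o\mu_o(\Pi_l)\,\varrho_o(\Pi_l)^3.$$
The three summands have the same expectation. In the one with $l=0$, only $\varrho_o$ depends on $\mathbf i$. Using (6.2) and (6.1), we obtain $n\,\mathbb E|\mathscr A\varphi|\le C\theta^{21/10}\pi_\ell+n^{-K}$. ∎

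*Proof of Theorem 2.7.* Integrate Lemma 6.3 from $t$ to $t_*$. The jumps of $f_t$ at grid times are nonnegative, so
$$\mathbb P\big(\Lambda_t(U_t\Pi)\ge\ell+1\big)\le\mathbb Ef_t(U_t\Pi)\le\mathbb Ef_{t_*}(U_{t_*}\Pi)+t_*\big(C\theta^2\pi_\ell+n^{-K}\big).$$
By Lemma 6.2, it follows that $\pi_{\ell+1}\le\theta\pi_\ell+n^{-K}$ for all fixed $\ell,K$ and large $n$. Iterating from $\pi_1\le1$, we find for every $K$ a fixed $\ell$ with $\pi_\ell\le n^{-K}$. Thus $\Lambda_0(\Pi)\prec1$. Since $\|G(z_0,\Pi)\|_\star^3\le2\theta^3\Lambda_0(\Pi)$, the theorem follows. ∎
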